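\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\BB}{\mathcal{B}}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Bernoulli convolutions and Lehmer's problem]{Absolute continuity of Bernoulli convolutions near $1$ and Lehmer's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if $\lambda$ is close to $1$ and the Bernoulli convolution $\nu_\lambda$ does not have a continuous density, then $1/\lambda$ is extremely close to an algebraic integer whose Mahler measure is barely larger than $1$. Hence Lehmer's conjecture implies that $\nu_\lambda$ has a continuous density for \emph{every} $\lambda$ close to $1$. Unconditionally, $\nu_\lambda$ has a continuous density for $\lambda=e^{-1/n}$ and $\lambda=\pi^{-1/n}$ when $n$ is large. These appear to be the first specific transcendental parameters for which absolute continuity is known. The results hold for all homogeneous self-similar measures on the line.
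\end{abstract}

\maketitle

\section{Introduction and statement of main results}

\subsection{Introduction}

We first explain the results informally. Definitions and exact statements follow in the next subsections.

Erd\H{o}s proved in 1940 that the Bernoulli convolution $\nu_\lam$ is absolutely continuous for almost every $\lam$ close to $1$. It has been open since then whether the word ``almost'' can be removed. The known results on absolute continuity are of two kinds:
\begin{itemize}
\item Results for typical parameters. They bound the size of the exceptional set, but do not decide any given parameter.
\item Results for algebraic parameters. They decide individual cases, but only countably many.
\end{itemize}
To our knowledge, absolute continuity has not been established at any specific transcendental parameter, nor on any interval of parameters, even under standard conjectures.

In this article we show that, near $1$, the only possible obstruction is the presence of nearby algebraic integers of very small Mahler measure. Lehmer's conjecture says that such numbers do not exist, so it implies that there are no exceptional parameters near $1$. Without any conjecture, classical transcendence measures keep such numbers away from parameters like $e^{-1/n}$.

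Let $\|y\|$ be the distance from $y$ to $\Z$, and let $\theta$ be a suitable power of $1/\lam$. The proof has three ingredients:
\begin{enumerate}
\item An integrability criterion. If $\sum_{n<L}\|t\theta^n\|^2$ is at least of order $\log L$, even after a few short intervals of indices are deleted, then a power of the Fourier transform is integrable. Pointwise, this hypothesis gives only logarithmic decay. The gain comes from a duplication of variables, of the kind used by Ginibre \cite{Ginibre} and by Regev and Stephens-Davidowitz \cite{RS}.
\item Hankel determinants, as in the work of Pisot \cite{Pisot} (see also \cite[Chapter I]{Salem} and \cite{Cantor}). Each scale with a nonzero determinant contributes a fixed amount to the sum. A long run of zero determinants yields a linear recurrence, and an algebraic integer of small Mahler measure near $\theta$.
\item An induction on scales, which pays for these long runs. Where a recurrence breaks down, a smaller copy of the whole problem begins. A good algebraic approximation to $\theta$ forces many such breakdowns.
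\end{enumerate}

\subsection{Self-similar measures and Mahler measure}

Let $m\ge2$, let $a_1,\ldots,a_m$ be distinct real numbers, and let $p=(p_1,\ldots,p_m)$ be a probability vector with positive entries. For $\lam\in(0,1)$, the \emph{homogeneous self-similar measure} $\mu_\lam$ with these data is the law of $\sum_{n\ge0}X_n\lam^n$, where the $X_n$ are independent and equal $a_i$ with probability $p_i$. We write $\widehat\mu(\xi)=\int e^{2\pi i\xi x}\,d\mu(x)$. A measure with integrable Fourier transform has a continuous density.

The \emph{Mahler measure} of a polynomial $P(z)=a\prod_i(z-\alpha_i)$ is
\[
M(P)=|a|\prod_i\max(1,|\alpha_i|).
\]
For an algebraic number $\alpha$, we denote by $M(\alpha)$ the Mahler measure of its minimal polynomial over $\Z$. \emph{Lehmer's conjecture}, which originates in \cite{Lehmer} and is open, asserts that the values $M(\alpha)>1$ stay bounded away from $1$.

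\subsection{Bernoulli convolutions}

The Bernoulli convolution $\nu_\lam$ is the measure $\mu_\lam$ with digits $\pm1$ and equal weights. We refer to \cite{PSS} for its early history. For $\lam\in(1/2,1)$, Erd\H{o}s \cite{Erdos39} showed that $\nu_\lam$ is singular if $1/\lam$ is a Pisot number. Further singular parameters, including the reciprocals of the quartic Salem numbers in $(1,2)$, were found recently in \cite{OpenAI}; see also \cite{CFMZ}. The preprint \cite{OpenAI} also characterizes singularity by an infinite condition of approximation by algebraic units.

On the positive side, the theorem of Erd\H{o}s \cite{Erdos40} quoted above was refined by Kahane \cite{Kahane}, and extended to almost every $\lam\in(1/2,1)$ by Solomyak \cite{Solomyak}. Building on Hochman's work \cite{Hochman}, Shmerkin \cite{Shmerkin14} proved that the exceptional set has Hausdorff dimension zero, and later obtained $L^q$ densities \cite{Shmerkin19}. These proofs need power decay of the Fourier transform, which is very hard to verify at a given parameter.

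The first algebraic examples beyond the roots of $1/2$ are due to Garsia \cite{Garsia}. Varj\'u \cite{VarjuAC} proved absolute continuity for algebraic $\lam$ that are close to $1$ in terms of $M(\lam)$. This was extended by Kittle \cite{Kittle} and by Kittle and Kogler \cite{KK24}, who have recently obtained continuous densities for such parameters \cite{KK26}.

Much more is known about dimension. Breuillard and Varj\'u \cite{BV} proved that Lehmer's conjecture implies $\dim\nu_\lam=1$ for all $\lam$ near $1$, and gave the first specific transcendental parameters of full dimension. Varj\'u \cite{VarjuDim} then showed that $\dim\nu_\lam=1$ for all transcendental $\lam\in(1/2,1)$. Our first result strengthens the conditional theorem of Breuillard and Varj\'u from full dimension to a continuous density.

\begin{thm}\label{thm:lehmer}
If Lehmer's conjecture is true, then there is $\lam_0<1$ such that $\nu_\lam$ is absolutely continuous, with a continuous density, for every $\lam\in(\lam_0,1)$.
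\end{thm}

This is a consequence of the following unconditional statement.

\begin{thm}\label{thm:main}
Fix digits $a_1,\ldots,a_m$ and weights $p$ as above, and a positive integer $A$. There is $c=c(A,p)>0$ such that, for every $\lam\in(1-c,1)$, at least one of the following holds.
\begin{enumerate}
\item[(a)] $\int|\widehat{\mu_\lam}(\xi)|\log^A(2+|\xi|)\,d\xi<\infty$. In particular, $\mu_\lam$ has a continuous density.
\item[(b)] There is a real algebraic integer $\alpha>1$ with $M(\alpha)<1+1/A$ and
\[
|\lam^{-1}-\alpha|<\exp\bigl(-e^{c/(1-\lam)}(\deg\alpha)^A\bigr).
\]
\end{enumerate}
\end{thm}

Lehmer's conjecture excludes (b) for large $A$, which gives Theorem \ref{thm:lehmer}, and also its analog for biased Bernoulli convolutions.

\subsection{Transcendental parameters}

A real number $x$ has \emph{finite transcendence type} if there are $A,C$ such that
\begin{equation}\label{eq:type}
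|F(x)|\ge\exp\bigl(-C(\deg F+\log\ell(F))^A\bigr)\quad\text{for all nonzero }F\in\Z[z],
\end{equation}
where $\ell(F)$ is the sum of the absolute values of the coefficients. The numbers $e$, $\pi$ and $\log2$ have this property \cite[Theorems 2--4]{NW}, and so do their reciprocals.

\begin{thm}\label{thm:explicit}
Let $x\in(0,1)$ have finite transcendence type. For all sufficiently large $n$, the measure $\nu_\lam$ has a continuous density for $\lam=x^{1/n}$ and for $\lam=1-x/n$. In particular, this holds for
\[
\lam=e^{-1/n},\qquad \lam=\pi^{-1/n},\qquad \lam=(\log 2)^{1/n}.
\]
The same is true of $\mu_\lam$, for any fixed digits and weights.
\end{thm}

Some remarks are in order.
\begin{enumerate}
\item Theorem \ref{thm:main} also applies to algebraic parameters. Let $\lam$ have degree $d$, and suppose $M(\lam)\ge1+1/A$. Liouville's inequality excludes (b) as soon as $1-\lam\le c/\log(3d+\log M(\lam))$. For comparison, the condition for a continuous density in \cite[Theorem 1.3]{KK26} requires $1-\lam\le(1+d+\log M(\lam))^{-3}$.
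\item The transform $\widehat{\nu_\lam}$ has no power decay if $1/\lam$ is a Salem number (\cite{Kahane}, \cite[Lemma 5.2]{PSS}). So a proof of power decay for all $\lam$ near $1$ would settle Lehmer's conjecture for Salem numbers. We neither use nor obtain power decay.
\item We do not remove the hypothesis from Theorem \ref{thm:lehmer}, and the method does not reach the whole interval $(1/2,1)$. The constants are effective but very poor.
\end{enumerate}

\section{Background and preliminary results}

\subsection{Conventions}

We fix the integer $A$ and put
\[
\gamma=\frac1{20A},\quad Q=400A,\quad c_1=\frac{\gamma}{20^4},\quad J=2(Q+1)+\frac2{c_1},\quad \chi_0=\frac1{20J}.
\]
Throughout, $\theta$ is a real number with $\log\theta\in[\chi_0/2,\chi_0]$. Thus
\begin{equation}\label{eq:theta}
\theta<1.1,\qquad\theta^2<1+1/A,\qquad\theta^{12J}<2.
\end{equation}
Until Section \ref{sec:proofmain}, the positive constants $C,c$ and all implied constants depend only on $A$. A set is \emph{$L$-thin} if it is a union of at most $Q+1$ intervals, each of length at most $L^\gamma$. We write $S$ for the shift on sequences, $(Sx)_t=x_{t+1}$. Integrals over the unit circle are with respect to normalized arc length.

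\subsection{Determinants and heights}

For a matrix $X$ with $r$ columns, let $\|X\|_2$ be its Hilbert--Schmidt norm, and put
\[
\vol X=\det(X^*X)^{1/2},\qquad\Delta(X)=\log\det(I+X^*X).
\]
The following facts are read off from singular values. The quantity $\Delta$ does not increase when we pass to a submatrix, or multiply on either side by a contraction. For $a\ge1$ we have $\Delta(aX)\le a^2\Delta(X)$ and $\Delta(aX)\le\Delta(X)+2r\log a$. If $X$ has rank at most $k$, then
\begin{equation}\label{eq:rank}
\Delta(X)\le k\log(1+\|X\|_2^2/k)\le\|X\|_2^2.
\end{equation}
For positive semidefinite $Y,Y'$ one has $\det(I+Y+Y')\le\det(I+Y)\det(I+Y')$. It follows that $\Delta(X+X')\le2\Delta(X)+2\Delta(X')$. Likewise, if $X=X'+X''+X'''$ and $\sigma>0$, then
\begin{equation}\label{eq:vol}
2\log\vol X\le r\log(3\sigma^2)+\Delta(X'/\sigma)+\Delta(X''/\sigma)+\Delta(X'''/\sigma).
\end{equation}

We identify a sequence $(s_t)_{t\ge0}$ with the series $\sum s_tz^t$. Let $\TT_n(s)$ be the $n\times n$ lower triangular Toeplitz matrix of multiplication by $s$ modulo $z^n$. The next lemma is a form of Szeg\H{o}'s inequality.

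\begin{lemma}\label{lem:szego}
If $U,f$ are polynomials with $U(0)=1$ and $Us\equiv f \pmod{z^n}$, then
\[
\Delta(\TT_n(s))\le n\int_{|z|=1}\log(|U|^2+|f|^2).
\]
\end{lemma}
\begin{proof}
By the Fej\'er--Riesz theorem, there is a polynomial $G$ without zeros in the open unit disk such that $|G|^2=|U|^2+|f|^2$ on the circle. The integral in the statement equals $2\log|G(0)|$. Put $Y=\TT_n(U/G)$ and $Y'=\TT_n(f/G)=\TT_n(s)Y$. By Parseval's identity,
\[
Y^*\bigl(I+\TT_n(s)^*\TT_n(s)\bigr)Y=Y^*Y+Y'^*Y'\le I.
\]
Now take determinants, and use $\det Y=G(0)^{-n}$.
\end{proof}

For a nonzero real polynomial $P$, let $H_m(P)$ be the volume spanned by the coefficient vectors of $P,zP,\ldots,z^{m-1}P$, with $H_0(P)=1$. It depends only on the values of $|P|$ on the unit circle. The following properties are standard; compare \cite{BoVa}.

\begin{lemma}\label{lem:height}
\begin{enumerate}
\item The ratio $H_m(P)/M(P)^m$ is at least $1$, and is nondecreasing in $m$.
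\item If $P\in\Z[z]$ is primitive of degree $d$, then $H_m(P)$ is the covolume of the rank $d$ lattice
\[
\Lambda_m(P)=\{y\in\Z^{m+d}:(P(S)y)_t=0\text{ for }0\le t<m\}.
\]
\item If $P_0\in\Z[z]$ is monic and irreducible of degree $d$, then
\[
H_m(P_0^k)\le(m+kd)^{k^2d}M(P_0)^{k(m+kd)}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The ratio $H_{m+1}(P)/H_m(P)$ is the minimum of $\|PF\|_2$ over monic $F$ of degree $m$, and $\|PF\|_2\ge M(PF)\ge M(P)$. This gives (1). By Gauss's lemma, $P,\ldots,z^{m-1}P$ generate a primitive sublattice of $\Z^{m+d}$. Such a lattice has the same covolume as its orthogonal lattice \cite{Schmidt}, which gives (2).

For (3), the solutions whose first $kd$ entries form a unit vector are a basis of $\Lambda_m(P_0^k)$. Another basis of its complex span consists of the vectors $\bigl(\binom ti\alpha^{t-i}\bigr)_t$, with $P_0(\alpha)=0$ and $0\le i<k$. The transition determinant is a confluent Vandermonde determinant, of modulus $|\operatorname{disc}P_0|^{k^2/2}\ge1$. Apply Hadamard's inequality to the second basis.
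\end{proof}

\subsection{Exponential polynomials}

Let $V_j$ be the space of real sequences $(q(t)\theta^t)_{t\in\Z}$ with $\deg q<j$; this is the kernel of $(S-\theta)^j$. For a solution $u$ of a recurrence of order $j$, we write $|u|_t=\max_{0\le i<j}|u_{t+i}|$. If $|\alpha|\le2$, this is within a factor $C^j$ of $\max_{0\le i<j}|((S-\alpha)^iu)_t|$. We need three elementary estimates.

First, suppose that all $j$ characteristic roots lie within $\delta\le(\theta-1)/2$ of $\theta$. Newton's interpolation formula for $z^n$ at these roots gives
\begin{equation}\label{eq:growth}
|u_{t+n}|\le C^j(1+|n|)^j\max_\pm(\theta\pm\delta)^n\,|u|_t\qquad(n\in\Z).
\end{equation}
In particular, for $u\in V_j$, $j\le L$ and $t,t'\in[0,L]$,
\begin{equation}\label{eq:growthV}
|u|_t=\theta^{t-t'}e^{O(j\log L)}|u|_{t'}.
\end{equation}

Second, let $F$ be a real polynomial of degree at most $d$, with $M(F)\ge1$ and $F(\theta)\ne0$. Its Taylor coefficients at $\theta$ have absolute sum at most $C^dM(F)$, and $S-\theta$ is nilpotent on $V_j$. Inverting $F(S)$ by a finite geometric series, we get
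\begin{equation}\label{eq:inverse}
|u|_t\le\bigl(C^{d+1}M(F)/|F(\theta)|\bigr)^j\,|F(S)u|_t\qquad(u\in V_j).
\end{equation}

Third, let $u$ be any sequence such that $|(S-\alpha)^ku|\le\delta$ on $[t_0,t_0+n)$, where $|\alpha|\le2$. Let $u'$ solve $(S-\alpha)^ku'=0$ and agree with $u$ on $[t_0,t_0+k)$. Solving the recurrence for $u-u'$ gives
\begin{equation}\label{eq:approx}
|u_t-u'_t|\le3^n\delta\qquad(t_0\le t<t_0+n).
\end{equation}

\subsection{Integrable Fourier transforms}

Given $\beta\ge1$, put $\kappa=2\pi^2/(\theta^2-1)$ and
\[
\psi(y)=e^{-\beta\sin^2\pi y},\qquad\Psi_n(t)=\prod_{i=0}^{n-1}\psi(t\theta^i),\qquad g(u)=e^{-\kappa\beta u^2}.
\]
Note that $g(u)^{1/2}\le\prod_{i\ge1}\psi(u\theta^{-i})$. For $a\in\R$, define a measure on $\R$ by
\[
d\mu_{a,n}(u)=\theta^ng(u)\Psi_n(a+u)\,du,
\]
and write $|\mu_{a,n}|$ for its mass. If $\mu_{0,n}$ is concentrated near $0$, then every $\mu_{a,n}$ is concentrated near a single point, in the following sense.

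\begin{lemma}\label{lem:dup}
We have $|\mu_{a,n}|\le|\mu_{0,n}|$. Moreover, for every $h>0$ there is $u_*\in\R$ such that
\[
\mu_{a,n}\{|u-u_*|>2h\}\le2\,|\mu_{0,n}|^{3/4}\,\mu_{0,n}\{|u|>h\}^{1/4}.
\]
\end{lemma}
\begin{proof}
We drop the index $n$. The first claim holds because $\Psi$ is a sum of cosines with nonnegative coefficients, and $\widehat g\ge0$. Next, the kernel
\[
\Gamma(x,y)=\Psi(x+y)\Psi(x-y)=e^{-\beta n}\exp\Bigl(\beta\sum_{i<n}\cos(2\pi x\theta^i)\cos(2\pi y\theta^i)\Bigr)
\]
is positive semidefinite, as one sees by expanding the exponential. Put
\[
\langle f,f'\rangle=2\theta^{2n}\iint\Gamma(x,y)f(x)f'(y)\,dx\,dy,
\]
and let $f_a(x)=g(x-a)^2$ and $f(y)=g(y)^2\mathbf 1_{|y|>h}$. The substitution $u=x+y$, $u'=x-y$ shows that
\[
\langle f_a,f\rangle=(\mu_a\times\mu_a)\{|u-u'|>2h\},\qquad\langle f_a,f_a\rangle=|\mu_{2a}||\mu_0|\le|\mu_0|^2.
\]
Also $\langle f,f\rangle\le\langle f_0,f\rangle\le2|\mu_0|\,\mu_0\{|u|>h\}$. Let $\omega=\inf_{u_*}\mu_a\{|u-u_*|>2h\}$. Then $\omega^2\le\omega|\mu_a|\le\langle f_a,f\rangle$, and the Cauchy--Schwarz inequality finishes the proof.
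\end{proof}

The next proposition takes over the role that power decay plays in \cite{Shmerkin14}.

\begin{prop}\label{prop:integrable}
Let $D\ge1$. Suppose that
\begin{equation}\label{eq:robust}
\sum_{n\in[0,L)\setminus\BB}\|t\theta^n\|^2\ge\frac{\log L}{D}
\end{equation}
for all integers $L\ge e^D$, all $t\in[1,\theta]$ and all $L$-thin sets $\BB$. If $\beta\ge CD$, then
\[
\int_\R\prod_{n\ge0}\psi(\xi\theta^{-n})\,\log^A(2+|\xi|)\,d\xi<\infty.
\]
\end{prop}
\begin{proof}
Put $W(n)=\theta^n\int_1^\theta\Psi_n(t)\,dt$. This bounds the integral of the infinite product over $[\theta^n,\theta^{n+1}]$. Choose $n_0=O(1)$ such that for each $t\in[1,\theta]$ there is $i<n_0$ with $t\theta^i\in[5/4,3/2]$. It is enough to prove that
\begin{equation}\label{eq:W}
W(n)\le n^{-Q}\qquad(n\ge n_0).
\end{equation}

\emph{Small $n$.} We use the Erd\H{o}s--Kahane count. Let $x_i$ be the integer nearest to $t\theta^i$, and call $i$ bad if $\|t\theta^i\|\ge1/5$. Given $x_i$, there are at most three choices for $x_{i+1}$, and only one if neither $i$ nor $i+1$ is bad. Each bad index contributes a factor at most $e^{-\beta/3}$ to $\Psi_n(t)$, and there is at least one. Finally, $x_{n-1}$ confines $t$ to an interval of length $\theta^{1-n}$. Hence
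\[
W(n)\le\theta\sum_{k\ge1}(9ne^{-\beta/3})^k\le e^{-\beta/4}\le n^{-Q}\qquad(n_0\le n\le e^{\beta/(20Q)}).
\]

Now let $L>e^{\beta/(20Q)}$, and assume \eqref{eq:W} for $n<L$. Put $l=\lfloor L^\gamma\rfloor$, $h=\theta^{-l/2}$ and $r=\beta^{-1/2}$. Since $\beta$ is large, $l\ge\beta$.

\emph{Consequences of the induction hypothesis.} For $n\le L-l$ and $k\ge-n$,
\[
\mu_{0,n}\{\theta^k\le|u|\le\theta^{k+1}\}\le2g(\theta^k)^{1/2}W(n+k).
\]
For $k<l$ we use \eqref{eq:W}, or $W(n+k)\le C$ if $n+k<n_0$. For $k\ge l$ we use $W(n+k)\le\theta^{L+k+1}$ and $g(\theta^k)^{1/2}\le\exp(-\theta^{2k})$; these terms add up to less than $L^{-Q}$. Therefore
\begin{equation}\label{eq:mass}
|\mu_{a,n}|\le C\quad(a\in\R,\ n\le L-l),\qquad\mu_{0,l}\{|u|>h\}\le Cl^{1-Q}.
\end{equation}

\emph{Cells.} An \emph{$n$-cell} is an interval $I=\theta^{-n}[a,a+r]$. Apply Lemma \ref{lem:dup} to $\mu_{a,l}$, and let $I^+$ be the $(n+1)$-cell centered at $\theta^{-n}(a+u_*)$. Let $\mathcal J(I)$ consist of those $(n+l)$-cells of a fixed grid that meet $I\setminus I^+$. To $I'\in\mathcal J(I)$ we assign the weight $\omega(I')=\sup_{t\in I'}\Psi_l(t\theta^n)$. We claim that
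\begin{equation}\label{eq:jump}
\sum_{I'\in\mathcal J(I)}\omega(I')\le L^{-2}.
\end{equation}
Indeed, $|(\log\Psi_l)''|\le\kappa\beta\theta^{2l}$, so $\Psi_l(y+y')+\Psi_l(y-y')\ge c\Psi_l(y)$ for $|y'|\le r\theta^{-l}$. Thus $\omega(I')$ is at most $C$ times the average of $\Psi_l(t\theta^n)$ over the concentric interval $3I'$. In the coordinate $u=t\theta^n-a$, these intervals lie in $\{|u|\le2r,\ |u-u_*|>2h\}$, where $g\ge c$. By Lemma \ref{lem:dup} and \eqref{eq:mass}, the sum is at most $Cr^{-1}l^{(1-Q)/4}\le L^{-2}$.

\emph{Itineraries.} Cover $[1,\theta]$ by at most $C\sqrt\beta$ cells of level $0$. Each $t\in[1,\theta]$ starts in such a cell. From a cell $I\ni t$ it moves to $I^+$ if $t\in I^+$. Otherwise it \emph{jumps} to a cell of $\mathcal J(I)$ containing $t$. We stop as soon as $Q+1$ jumps have been made or the level exceeds $L-l$. The weight of an itinerary is the product of the weights of its jumps. An itinerary is determined by its first cell, and the levels and targets of its jumps. By \eqref{eq:jump}, those with $k$ jumps have total weight at most $C\sqrt\beta L^{-k}$.

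Suppose that $t$ follows an itinerary ending in an $n$-cell $I$, so that $l\le n\le L$. Then $\Psi_n(t)$ is at most the weight of the itinerary. If there are at most $Q$ jumps, then the ranges of levels jumped over, together with $[n,L)$, form an $L$-thin set. In that case \eqref{eq:robust} and $\sin^2\pi y\ge4\|y\|^2$ give an extra factor $L^{-4\beta/D}\le L^{-Q-1}$. Finally, $\Psi_L(t)=\Psi_n(t)\Psi_{L-n}(t\theta^n)$, and \eqref{eq:mass} gives
\[
\theta^L\int_I\Psi_{L-n}(t\theta^n)\,dt\le C.
\]
Summing over itineraries, we obtain $W(L)\le C\sqrt\beta L^{-Q-1}\le L^{-Q}$.
\end{proof}

\section{Proofs of main results}

\subsection{A Diophantine estimate}

It remains to verify \eqref{eq:robust}. Let $B$ be sufficiently large in terms of $A$. Until the end of Section \ref{sec:induction} we assume that
\begin{equation}\label{eq:H}
|\theta-\alpha|\ge\exp\bigl(-e^{B/20}(\deg\alpha)^A\bigr)
\end{equation}
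for all real algebraic integers $\alpha$ with $M(\alpha)\le\theta^2$.

The induction requires a wider class of sequences than $t\theta^n$. Let $j,L$ be positive integers, and let
\[
B\theta^j\le T\le\log L,\qquad\eta=\exp(-T^{1/4}).
\]
A \emph{$(j,T,L)$-system} is a decomposition of an integer sequence into real sequences,
\[
x_t=v_t+\e_t+s_t\qquad(0\le t<L),
\]
such that
\[
v\in V_j,\qquad\tfrac14\le|v|_0\le L,\qquad|\e_t|\le\tfrac12,\qquad\Delta(\TT_n(s))\le\eta n\quad(n\le L).
\]
We call $\e$ the \emph{noise}. The \emph{cost} of a set $I$ of indices is $\sum_{t\in I}\e_t^2$.

The term $s$ may be large, but it has little effect on determinants. A Hankel matrix $(s_{a+t+i})_{t,i}$ that involves only indices below $n$ is, after reversing its columns, a submatrix of $\TT_n(s)$. So it satisfies $\Delta\le\eta n$. In particular $|s_t|\le e^{\eta(t+1)}$. We will use these facts without comment, as well as the bound $j\le C\log T$.

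\begin{prop}\label{prop:cost}
Let $w=c_1/(200B)$. In every $(j,T,L)$-system, the cost of $[0,L)$ is at least $w\theta^{-12j}T$. If $wT\ge\theta^{6j}/100$, then the same bound holds for $[0,L)\setminus\BB$, for every $L$-thin set $\BB$.
\end{prop}

In the next two subsections we fix a $(j,T,L)$-system, and put
\[
R_*=\bigl\lceil\exp\bigl((\log L)^{1/3}\bigr)\bigr\rceil,\qquad l=\lfloor L^{\gamma/3}\rfloor,\qquad\delta=e^{-l^2}.
\]
Since $B$ is large,
\begin{equation}\label{eq:Rstar}
R_*^{-1/2}\log L\le\eta\qquad\text{and}\qquad 1/\eta\le l.
\end{equation}

\subsection{Hankel determinants}

Fix an integer $b\in[L^\gamma,L^{2\gamma}]$. We call $d\ge0$ \emph{normal} if $\det(x_{b+t+i})_{0\le t,i<d}\ne0$; thus $0$ is normal. If $d$ is normal, there is a primitive $P\in\Z[z]$ of degree $d$, with positive leading coefficient, such that $(P(S)x)_{b+t}=0$ for $0\le t<d$.

If this relation first fails at $t=N$, then the next normal index is $N+1$. To see this classical fact, use column operations to replace each column $i\ge d$ by $((P(S)x)_{b+t+i-d})_t$. For sizes in $(d,N]$, column $d$ vanishes. For size $N+1$ we get a block triangular matrix whose second diagonal block is anti-triangular with nonzero antidiagonal.

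We define the local cost
\[
K(n,N)=\sum_{0\le t<3N}\min\Bigl(1,\frac{t+1}n\Bigr)\e_{b+t}^2.
\]
A matrix $(\e_{b+t+i})_{t,i\ge0}$ with at most $n$ columns, in which $t+i<3N$, has squared Hilbert--Schmidt norm at most $nK(n,N)$.

\begin{lemma}\label{lem:gap}
Let $b\le n\le L^{2\gamma}$ and $N=Rn\le L/10$ be integers such that no index in $(n,N]$ is normal. Assume that
\[
\log R\ge(B\theta^j)^{1/3},\qquad K(n,N)\le\exp(\sqrt R).
\]
Put $\zeta_0=\max(\eta,R^{-1/2})$ and $m=\lfloor N/4\rfloor$. Let $P$ be the polynomial attached to the largest normal $d\le n$. Write $P=P_1P_2$, where the monic factor $P_1$ collects the roots within $e^{-\zeta_0N}$ of $\theta$. Then $P$ is monic, $1\le\deg P_1\le j$, and
\begin{equation}\label{eq:excess}
\log H_m(P)\le m\log M(P_1)+Cj^3\zeta_0m,\qquad\log M(P_2)\le Cj^3\zeta_0.
\end{equation}
\end{lemma}
\begin{proof}
The hypotheses make $j^3\zeta_0$ as small as we wish, and give $j\log L\le n\le\zeta_0N$. The sequence $P(S)x$ vanishes on $[b,b+N)$. So the columns of
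\[
X=(x_{b+t+i})_{0\le t<m+d,\ 0\le i<d}
\]
lie in $\Lambda_m(P)$. They are independent because $d$ is normal. Hence $H_m(P)\le\vol X$.

Split $X=X_v+X_\e+X_s$. The first matrix has rank at most $j$, and entries at most $\theta^me^{O(n)}$. By \eqref{eq:rank}, $\Delta(X_\e)\le n\log(1+K(n,N))\le2\zeta_0N$. Also $\Delta(X_s)\le\eta N$. Now \eqref{eq:vol} with $\sigma=1$ gives
\[
\log H_m(P)\le jm\log\theta+O(j\zeta_0N),
\]
so that $M(P)\le\theta^{j+1/2}$. Thus $k=\deg P_1\le j$. Moreover, at most $2j+1$ roots of $P$ lie within $(\theta-1)/2$ of $\theta$, and therefore $|P_2(\theta)|\ge e^{-O(j\zeta_0N)}$.

On $[b,b+N)$ we have $|P(S)v|=|P(S)(\e+s)|\le e^{O(\zeta_0N)}$. By \eqref{eq:inverse},
\begin{equation}\label{eq:P1v}
|P_1(S)v|_t\le e^{O(j^2\zeta_0N)}\qquad(b\le t\le b+N-j).
\end{equation}
Since $|v|_{b+N-j}\ge\theta^Ne^{-O(n)}$ by \eqref{eq:growthV}, we must have $k\ge1$.

We now bound $\vol X$ again. Keep its first $k$ columns, each of norm at most $\theta^me^{O(\zeta_0N)}$. Replace the others by the columns of $Y=((P_1(S)x)_{b+t+i})_{t,i}$, where $0\le i<d-k$. This does not change the volume. We have $Y=XE$, with $E$ of operator norm at most $3^j$. Thus $\Delta(X_\e E)$ and $\Delta(X_sE)$ are $O(j\zeta_0N)$. By \eqref{eq:P1v} and \eqref{eq:rank}, $\Delta(X_vE)=O(j^3\zeta_0N)$. Using \eqref{eq:vol} for $Y$, we get
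\[
\log H_m(P)\le km\log\theta+O(j^3\zeta_0N).
\]
As $km\log\theta=m\log M(P_1)+O(1)$, this is the first bound in \eqref{eq:excess}. The second follows from Lemma \ref{lem:height}(1). It shows that $M(P_2)<2$, so $P$ is monic.
\end{proof}

\begin{cor}\label{cor:alpha}
Let $b\le n\le L^{2\gamma}$ and $Rn\le L/10$ be integers, with $R\ge R_*$. If no index in $(n,Rn]$ is normal, then there is a real algebraic integer $\alpha$ of degree at most $n$ such that
\[
M(\alpha)\le\alpha\, e^{Cj^3\eta},\qquad n\sqrt R\le\log\frac1{|\theta-\alpha|}\le L^{1/5}.
\]
\end{cor}
\begin{proof}
Lemma \ref{lem:gap} applies with $\zeta_0=\eta$, because every local cost is at most $L$. Let $\alpha$ be a root of $P_1$. All roots of $P_1$ lie within $e^{-n\sqrt R}$ of $\theta$. By Mahler's bound \cite{Mahler}, distinct conjugates of a number $\alpha$ of degree $d$ are at distance at least $d^{-(d+2)/2}M(\alpha)^{1-d}$. Here this is at least $e^{-Cn\log L}>2e^{-n\sqrt R}$. So $\alpha$ is real, and its other conjugates are roots of $P_2$. Hence $M(\alpha)\le\alpha M(P_2)\le\theta^2$. The last inequality in the statement follows from \eqref{eq:H}, since $e^B\le L$ and $n^A\le L^{1/10}$.
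\end{proof}

\begin{lemma}\label{lem:normal}
If $d\in[b,L/4]$ is normal, then $K(d,d)\ge\theta^{-6j}/100$. In every $(j,T,L)$-system, the cost of $[0,L)$ is at least $\theta^{-6j}/100$.
\end{lemma}
\begin{proof}
Apply \eqref{eq:vol} to $X=(x_{b+t+i})_{0\le t,i<d}$, with $\sigma=\theta^{-3j}/10$. The entries of $X_v$ are at most $\theta^{3d}e^{O(j\log L)}$, so $\Delta(X_v/\sigma)\le6jd\log\theta+d$. Also $\Delta(X_s/\sigma)\le3\eta d/\sigma^2\le d$. Since $\det X$ is a nonzero integer,
\[
0\le d\log(3/100)+2d+dK(d,d)/\sigma^2.
\]
This gives the first claim. For the second, take $b=n=\lceil L^\gamma\rceil$ and $R=\lceil L^{1/2}\rceil$. Then $n\sqrt R>L^{1/5}$, so by Corollary \ref{cor:alpha} there is a normal index in $(n,Rn]$.
\end{proof}

\subsection{The end of a recurrence}

Suppose that $x$ obeys a recurrence of small height for a long time. We show that a new system begins where the recurrence fails, and that its noise is a piece of the old noise.

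\begin{lemma}\label{lem:front}
Let $\zeta\ge\eta^{1/2}$ satisfy $\log(1/\zeta)\ge B^{1/5}j^2$. Let $m,\tau$ be integers with
\[
m\ge l,\qquad3m\le\tau\le L/2,\qquad2\eta\tau\le\zeta m.
\]
Let $P\in\Z[z]$ be monic of degree at most $m$, and write $P=P_1P_2$ with $P_1,P_2$ real, monic and coprime. Assume the following.
\begin{enumerate}
\item[(i)] $\log H_m(P)\le m\log M(P_1)+\zeta m$.
\item[(ii)] A solution $y$ of $P(S)y=0$ agrees with $x$ on $[\tau-3m,\tau)$, but $y_\tau\ne x_\tau$.
\item[(iii)] The cost of $[\tau-3m,\tau)$ is at most $\zeta^{-1/2}$.
\item[(iv)] $P_1$ divides a real monic polynomial $\Phi$ of degree $j'\in[1,2j+J]$, all of whose roots lie within $\delta$ of $\theta$, such that $|\Phi(S)v|\le\delta$ on $[\tau,\tau+l)$.
\end{enumerate}
Then $(\e_{\tau+t})_{0\le t<l}$ is the noise of a $(j',T',l)$-system, for every $T'$ with
\[
B\theta^{j'}\le T'\le\min\Bigl(\log l,\ \bigl(\tfrac1{10}\log(1/\zeta)\bigr)^4\Bigr).
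\]
\end{lemma}
\begin{proof}
As $P$ is monic, $y_t$ is an integer for all $t\ge\tau-3m$. Write $y=y'+y''$ with $P_1(S)y'=0$ and $P_2(S)y''=0$. Put $u=v-y'$ and $r=s-y''$. Then
\begin{equation}\label{eq:diff}
x-y=u+\e+r,
\end{equation}
and this vanishes on $[\tau-3m,\tau)$. The sequence $u$ solves a recurrence of order $p=j+\deg P_1=O(j)$ with roots within $\delta$ of $\theta$. We will show that $u$ and $r$ can play the roles of $v$ and $s$ after time $\tau$.

\emph{Step 1: a linear predictor for $r$.} Obtain the monic polynomial $\widetilde P$ from $P$ by replacing each root $\alpha$ of $P_1$ by $1/\overline\alpha$. On the unit circle $|\widetilde P|=|P|/M(P_1)$, so $H_m(\widetilde P)\le e^{\zeta m}$ by (i). On real polynomials of degree less than $2m$, consider the quadratic form
\[
\mathcal Q(F)=\|F\|_2^2+\sum_{\tau-3m\le t<\tau+m}(F(S)s)_t^2.
\]
The Hankel matrix in the second term has $\Delta\le\eta(\tau+3m)\le\zeta m$. So the Gram determinant of $\widetilde P,z\widetilde P,\ldots,z^{m-1}\widetilde P$ for $\mathcal Q$ is at most $e^{3\zeta m}$. One of the vectors produced by Gram--Schmidt orthogonalization therefore has $\mathcal Q(F)\le e^{3\zeta}$. This $F$ is a monic multiple of $\widetilde P$, so $F(S)y''=0$.

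Put $U(z)=z^{\deg F}F(1/z)$, and write $(U*r)_t=\sum_iU_ir_{t-i}$. Then $U(0)=1$, $\deg U<2m$, and
\begin{equation}\label{eq:predictor}
\|U-1\|_2^2+\sum_{\tau-m\le t<\tau+m}(U*r)_t^2\le4\zeta.
\end{equation}

\emph{Step 2: the size of $u$.} For $\tau-p\le t<\tau$, it follows from \eqref{eq:diff}, \eqref{eq:predictor} and (iii) that
\[
|(U*u)_t|\le|(U*\e)_t|+|(U*r)_t|\le\tfrac12+2\zeta^{1/4}+2\zeta^{1/2}\le1.
\]
By \eqref{eq:growth}, the $\ell^2$ norm of $u$ on $(-\infty,\tau)$ is at most $(Cp)^{Cp}|u|_{\tau-p}\le\zeta^{-1/8}|u|_{\tau-p}$. Hence $|(U*u)_t-u_t|\le\frac12|u|_{\tau-p}$ for the same $t$, and we conclude that
\begin{equation}\label{eq:usmall}
|u|_{\tau-p}\le2.
\end{equation}
Consequently $r=-u-\e$ has $\ell^2$ norm at most $2\zeta^{-1/4}$ on $[\tau-3m,\tau)$. Now \eqref{eq:predictor} gives $|r_\tau|\le2\zeta^{1/2}+4\zeta^{1/4}\le1/4$. Since $x_\tau-y_\tau$ is a nonzero integer and $|\e_\tau|\le1/2$, we get $|u_\tau|\ge1/4$.

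\emph{Step 3: the Toeplitz matrices of $r$.} Let
\[
r^-=\sum_{-2m\le i<0}r_{\tau+i}z^i,\quad r^+=\sum_{0\le i<m}r_{\tau+i}z^i,\quad f_0=\sum_{0\le i<m}(U*r)_{\tau+i}z^i,
\]
and let $\Pi_+$ delete the negative powers of $z$. Then
\[
Ur^+\equiv f:=f_0-\Pi_+\bigl((U-1)r^-\bigr)\pmod{z^m}.
\]
We have $\|f_0\|_2\le2\zeta^{1/2}$ and $\int|(U-1)r^-|\le4\zeta^{1/4}$. Kolmogorov's inequality \cite[Theorem 4.2]{Duren} implies that $\int|\Pi_+G|^{1/2}\le C(\int|G|)^{1/2}$ for trigonometric polynomials $G$. So $\int|f|^{1/2}\le C\zeta^{1/8}$. Since $\log(|U|^2+|f|^2)\le2|U-1|+2|f|^{1/2}$, Lemma \ref{lem:szego} gives
\[
\Delta(\TT_n(r^+))\le C\zeta^{1/8}n\qquad(n\le m).
\]

\emph{Step 4: the new system.} By \eqref{eq:growth} and \eqref{eq:usmall}, $|u|\le C^l$ on $[\tau,\tau+2l]$. Also $\Phi(S)u=\Phi(S)v$, and the coefficients of $\Phi(z)-(z-\theta)^{j'}$ are at most $C^{j'}\delta$. Thus (iv) gives $|(S-\theta)^{j'}u|\le C^l\delta$ on $[\tau,\tau+l)$.

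Define $v'\in V_{j'}$ by $v'_t=u_{\tau+t}$ for $0\le t<j'$. By \eqref{eq:approx}, $|u_{\tau+t}-v'_t|\le e^{-l}$ for $0\le t<l$. By Step 2 and \eqref{eq:growth}, $1/4\le|v'|_0\le1/\zeta\le l$. Put $s'_t=r_{\tau+t}+u_{\tau+t}-v'_t$. For $n\le l$,
\[
\Delta(\TT_n(s'))\le C\zeta^{1/8}n+2n^2e^{-2l}\le\zeta^{1/10}n.
\]
Hence $(x-y)_{\tau+t}=v'_t+\e_{\tau+t}+s'_t$ is the required system.
\end{proof}

\subsection{Proof of Proposition \ref{prop:cost}}\label{sec:induction}

We use induction on $L$, for all $j$ and $T$ at once. If $wT<\theta^{6j}/100$, the claim follows from Lemma \ref{lem:normal}. So we assume $wT\ge\theta^{6j}/100$, that is,
\begin{equation}\label{eq:Tlarge}
c_1T\ge2B\theta^{6j}.
\end{equation}
Let $\BB$ be $L$-thin, and let $K_0$ be the cost of $[0,L)\setminus\BB$. We must show that $K_0\ge w\theta^{-12j}T$, and we may assume that $K_0\le T$.

Inside $[L^\gamma,L^{2\gamma}]$, each interval of $\BB$ has logarithmic length at most $\log2$. So, with $c_2=\gamma/(2Q+4)$, we can choose an integer $b$ such that
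\[
[b,bL^{c_2}]\subset[L^\gamma,L^{2\gamma}]\setminus\BB.
\]
Normal indices and local costs will refer to this $b$.

\medskip
\noindent\textbf{Case 1.} \emph{For some integer $n\in[b,bL^{c_2}]$, no index in $(n,R_*n]$ is normal.}

Take $\alpha$ from Corollary \ref{cor:alpha}. Let $P_0$ be its minimal polynomial and $d$ its degree. Define the real number $N$ by $|\theta-\alpha|=\theta^{-N}$. Then
\begin{equation}\label{eq:N}
L^\gamma<N\le CL^{1/5},\qquad d\le NR_*^{-1/2}.
\end{equation}
We will find many disjoint intervals of length $N$, each containing the end of a recurrence. Below, $o(N)$ denotes a quantity whose ratio to $N$ tends to $0$ as $B\to\infty$, uniformly in everything else.

\emph{The intervals.} Expanding $S-\alpha=(\theta-\alpha)+(S-\theta)$, we see that
\[
((S-\alpha)^kv)_0=(\theta-\alpha)^kq(k)\qquad(k\ge0)
\]
for a polynomial $q$ of degree less than $j$. Let $q_*$ be the maximum of $|q(k)|$ over the integers $0\le k\le2j+J$. Since $|v|_0\ge1/4$, we have $q_*\ge e^{-o(N)}$.

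Call an integer $k\in[0,j+J)$ \emph{good} if $|q(k)|\ge(2j+J)^{-j}q_*$. By Lagrange interpolation, fewer than $j$ integers in this range fail to be good. So at least $J+1$ are good. Put $t_k=kN-\log_\theta q_*$. For good $k$ and $0\le t\le L$, \eqref{eq:growthV} gives
\begin{equation}\label{eq:tk}
|(S-\alpha)^kv|_t=\theta^{t-t_k+o(N)},\qquad|(S-\alpha)^{k+1}v|_t\le\theta^{t-t_k-N+o(N)}.
\end{equation}
Taking $t=0$ and using $|v|_0\le L$, we find that $t_k\ge-o(N)$ for good $k$.

Discard the smallest good $k$. For the others, $k\ge1$ and $t_k\ge N-o(N)$. The intervals $I_k=[t_k-N/2,t_k+N/2)$ are disjoint, and lie in $[0,TN]\subset[0,L/2]$. Each interval of $\BB$ meets at most two of them. So at least $J-2(Q+1)=2/c_1$ of them avoid $\BB$. We claim that each such $I_k$ has cost at least
\begin{equation}\label{eq:claim1}
w\theta^{-12(j+J)}c_1T.
\end{equation}
Since $\theta^{12J}<2$, this will finish Case 1.

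\emph{A recurrence inside $I_k$.} Put $m_0=\lfloor N/T^4\rfloor$ and $\sigma=\theta^{-k}/10$, and note that $\sigma\ge1/(10T)$. The cost of $I_k$ is at most $T$. By the pigeonhole principle, there is an integer interval
\[
[t_0,t_0+3m_0)\subset[t_k-N/2,\,t_k-N/4]
\]
of cost at most $\sigma^2$. Consider the vectors $X_i=(x_{t_0+t+i})_{0\le t<m_0+kd}$. Let $\Pi$ be the orthogonal projection onto the complement of the span of $\Lambda_{m_0}(P_0^k)$. This complement has dimension $m_0$. Let $r\le m_0$ be least such that $\Pi X_0,\ldots,\Pi X_r$ are dependent. Then there is a primitive $F\in\Z[z]$ of degree $r$, with positive leading coefficient, such that $P=P_0^kF$ satisfies
\[
P(S)x=0\quad\text{on }[t_0,t_0+m_0).
\]
The lattice $\Lambda_{m_0}(P_0^k)$ and the columns of $X=(X_0,\ldots,X_{r-1})$ generate a sublattice of finite index in $\Lambda_{m_0-r}(P)$. Thus
\begin{equation}\label{eq:product}
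H_{m_0-r}(P)\le H_{m_0}(P_0^k)\vol(\Pi X).
\end{equation}
By Lemma \ref{lem:height}(3), Corollary \ref{cor:alpha}, \eqref{eq:N} and \eqref{eq:Rstar},
\[
\log H_{m_0}(P_0^k)\le km_0\log\alpha+\eta T^8m_0.
\]

Split $X=X_v+X_\e+X_s$. By \eqref{eq:tk} and \eqref{eq:approx}, on $[t_0,t_0+3m_0)$ the sequence $v$ is within $\theta^{-N/5}$ of a solution of $(S-\alpha)^ku=0$. Such solutions are killed by $\Pi$, so $\Delta(\Pi X_v/\sigma)\le1$. The choice of $t_0$ gives $\Delta(\Pi X_\e/\sigma)\le r$. Finally $\Delta(\Pi X_s/\sigma)\le\eta TN/\sigma^2\le\eta T^8m_0$. We insert these bounds in \eqref{eq:vol}, and use $\sqrt{3e}\,\sigma\le\alpha^{-k}/2$. Then \eqref{eq:product} becomes
\begin{equation}\label{eq:local}
\log H_{m_0-r}(P)\le k(m_0-r)\log\alpha-r\log2+\eta T^9m_0.
\end{equation}

On the other hand, $H_{m_0-r}(P)\ge M(P)^{m_0-r}$ and $M(P)\ge\alpha^k$. Hence $r\le2\eta T^9m_0$, and $\deg P\le3\eta T^9m_0$. Write $P=P_1P_2$ with $P_1=(z-\alpha)^k$. It also follows that
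\[
M(P_2)\le\exp(2\eta T^9)<(1+\theta)/2.
\]
So $P$ is monic, and all roots of $P_2$ are at distance at least $(\theta-1)/2$ from $\theta$.

\emph{The recurrence ends inside $I_k$.} Let $y$ be the solution of $P(S)y=0$ that agrees with $x$ on $[t_0,t_0+m_0)$. Suppose that they still agree up to $t_k+N/4$. At $t=\lfloor t_k+N/8\rfloor$ we would have $|P(S)v|_t\le e^{o(N)}$, because $P(S)v=-P(S)(\e+s)$ there. As $j\deg P=o(N)$, \eqref{eq:inverse} applied to $P_2$ would give $|(S-\alpha)^kv|_t\le e^{o(N)}$. This contradicts \eqref{eq:tk}. So there is a first $\tau\in[t_0+m_0,t_k+N/4]$ with $y_\tau\ne x_\tau$.

We apply Lemma \ref{lem:front} with $\zeta=\eta^{1/2}$, $m=\lfloor m_0/3\rfloor$ and $\Phi=(z-\alpha)^{k+1}$. The conditions on $\zeta$, $m$ and $\tau$ hold because $T\ge B\theta^j$, $N>L^\gamma$ and $\tau\le TN$. Condition (i) follows from \eqref{eq:local} and Lemma \ref{lem:height}(1), and (ii) has just been shown. Condition (iii) holds because $I_k$ has cost at most $T$. Condition (iv) follows from \eqref{eq:tk}, since $l^2=o(N)$. By \eqref{eq:Tlarge} we may take $T'=c_1T$.

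We obtain a $(k+1,c_1T,l)$-system whose noise is the restriction of $\e$ to $[\tau,\tau+l)\subset I_k$. The induction hypothesis gives \eqref{eq:claim1}.

\medskip
\noindent\textbf{Case 2.} \emph{For every integer $n\in[b,bL^{c_2}]$, some index in $(n,R_*n]$ is normal.}

Let $d_0<d_1<\cdots$ be the normal indices in $[b,bL^{c_2}/4]$. We call $(d_i,d_{i+1})$ a step, of length $\log(d_{i+1}/d_i)$. Each step has length at most $\log R_*$, and the lengths add up to at least $\frac12c_2\log L$. All local costs used below involve only indices in $[b,bL^{c_2}]$, which avoids $\BB$. Put
\[
\rho=B^{1/2}\theta^{6j}.
\]
A step is \emph{short} if its length is at most $\rho+1$, and \emph{long} otherwise.

Suppose first that the short steps have total length at least $\frac14c_2\log L$. Those starting in a given dyadic interval $[2^a,2^{a+1})$ have total length at most $\rho+2$. So at least $c\rho^{-1}\log L$ dyadic intervals contain some $d_i$. Choose one $d_i$ from each. The corresponding local costs $K(d_i,d_i)$ add up to at most $CK_0$. By Lemma \ref{lem:normal},
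\[
K_0\ge c\theta^{-6j}\rho^{-1}\log L=cB^{-1/2}\theta^{-12j}\log L\ge w\theta^{-12j}T.
\]

Otherwise, the long steps have total length at least $\frac14c_2\log L$. For a long step, put $n=d_i$, $N=d_{i+1}-1$, $R=N/n$ and $K=K(n,N)$. Then $\log R\ge\rho$, and $\log R$ is at least half the length of the step. The numbers $K$ add up to at most $CK_0$. Indeed, for fixed $t$, at most two long steps have $n\le t<3N$, and the weights $(t+1)/n$ of the later ones decrease geometrically. Since $B$ is large, it now suffices to show that each long step satisfies
\begin{equation}\label{eq:claim2}
K\ge cBw\,\theta^{-12j}\,\frac T{\log L}\,\log R.
\end{equation}

This is clear if $K\ge\log R$, because $Bw\le1$. So assume that $K\le\log R$; recall also that $K\le K_0\le T$. Lemma \ref{lem:gap} applies, and gives a monic polynomial $P=P_1P_2$ of degree $n$. As $N+1$ is normal, the recurrence first fails at position $\tau=b+N+n$.

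We apply Lemma \ref{lem:front} with $m=\lfloor N/4\rfloor$, $\zeta=\zeta_0^{1/2}$ and $\Phi=(z-\theta)^jP_1$. The conditions on $\zeta$, $m$ and $\tau$ hold because $\log R\ge\rho$, $n\ge L^\gamma$ and $\tau\le2N$. Condition (i) follows from \eqref{eq:excess}, and (ii) from the choice of $\tau$. The interval $[\tau-3m,\tau+l)$ lies in $[b+n,b+3N)$, so its cost is at most $K\le\min(T,\log R)\le\zeta^{-1/2}$. This gives (iii). Condition (iv) holds since $\Phi(S)v=0$ and $\zeta_0N\ge l^2$. Here $j'\le2j$, so by \eqref{eq:Tlarge} and $\log R\ge\rho$ we may take
\[
T'=\min\bigl(c_1T,\ (\tfrac1{40}\log R)^4\bigr).
\]
The induction hypothesis gives $K\ge w\theta^{-24j}T'$. Since $T\le\log L$ and $(\log R)^3\le2\log L$,
\[
T'\ge c\,\frac T{\log L}(\log R)^3\ge c\,\frac T{\log L}\,B\theta^{12j}\log R.
\]
This proves \eqref{eq:claim2}, and with it the proposition. \qed

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proofmain}

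From now on, constants may also depend on $p$. After scaling, we may assume that $a_1-a_2=1$. Since
\[
\Bigl|\sum_kp_ke^{2\pi ia_k\xi}\Bigr|^2\le1-4p_1p_2\sin^2\pi\xi,
\]
we have $|\widehat{\mu_\lam}(\xi)|\le\exp\bigl(-2p_1p_2\sum_{n\ge0}\sin^2(\pi\xi\lam^n)\bigr)$. Put
\[
q=\Bigl\lfloor\frac{\chi_0}{\log(1/\lam)}\Bigr\rfloor,\qquad\theta=\lam^{-q},\qquad\beta=2p_1p_2q.
\]
For $\lam$ close to $1$ we have $\log\theta\in[\chi_0/2,\chi_0]$. Let $D=\beta/C$, with $C$ from Proposition \ref{prop:integrable}, and let $B=c_1D/400$. Thus $w=2/D$. Both $q$ and $B$ are comparable to $1/(1-\lam)$, so $B$ is as large as we need.

Suppose that \eqref{eq:H} holds. Let $t\in[1,\theta]$ and $L\ge e^D$. Rounding $v_n=t\theta^n$ to the nearest integer gives a $(1,\log L,L)$-system with $s=0$ and $w\log L\ge2$. So Proposition \ref{prop:cost} yields \eqref{eq:robust}. By Proposition \ref{prop:integrable}, the function $G(\xi)=\prod_{n\ge0}\psi(\xi\theta^{-n})$ is integrable against $\log^A(2+|\xi|)$. As in \cite{Erdos40}, we split the indices into residue classes modulo $q$. This gives
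\[
|\widehat{\mu_\lam}(\xi)|\le\prod_{i=0}^{q-1}G(\lam^i\xi)^{1/q},
\]
and (a) follows from H\"older's inequality.

Suppose instead that \eqref{eq:H} fails for some $\alpha'$. Then $\alpha'>1$. Its positive $q$-th root $\alpha$ is an algebraic integer with $\deg\alpha\le q\deg\alpha'$. Moreover, $M(\alpha)\le M(\alpha')<1+1/A$ by \eqref{eq:theta}, and
\[
|\lam^{-1}-\alpha|\le|\theta-\alpha'|<\exp\bigl(-e^{B/20}q^{-A}(\deg\alpha)^A\bigr).
\]
If $c$ is small and $1-\lam<c$, then $e^{B/20}q^{-A}\ge e^{c/(1-\lam)}$, and (b) holds. \qed

\subsection{Proof of Theorem \ref{thm:explicit}}

Here constants may depend on $x$ as well. Choose an integer $A$ for which \eqref{eq:type} holds. For both choices of $\lam$ we have $1-\lam\le C/n$, so Theorem \ref{thm:main} applies when $n$ is large. Suppose that (b) holds with some $\alpha$ of degree $d$. Put $x'=\alpha^{-n}$ if $\lam=x^{1/n}$, and $x'=n(1-1/\alpha)$ if $\lam=1-x/n$. Then
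\[
|x-x'|\le n\exp(-e^{cn}d^A).
\]
The number $x'$ is algebraic of degree at most $d$. Since $M(\alpha)<2$, the standard inequalities for heights give $\log M(x')\le Cnd$. Its minimal polynomial $F$ therefore satisfies $\log\ell(F)\le Cnd$, and the mean value theorem gives
\[
|F(x)|\le\exp\bigl(Cnd-e^{cn}d^A\bigr).
\]
By \eqref{eq:type}, however, $|F(x)|\ge\exp(-C(nd)^A)$. For large $n$ these bounds are incompatible, whatever the value of $d$. Hence (a) holds. \qed

\begin{thebibliography}{99}

\bibitem{BoVa} E. Bombieri and J. D. Vaaler, \emph{Polynomials with low height and prescribed vanishing}, in: Analytic Number Theory and Diophantine Problems, Progr. Math. 70, Birkh\"auser, 1987.

\bibitem{BV} E. Breuillard and P. P. Varj\'u, \emph{On the dimension of Bernoulli convolutions}, Ann. Probab. 47 (2019).

\bibitem{Cantor} D. G. Cantor, \emph{Power series with integral coefficients}, Bull. Amer. Math. Soc. 69 (1963).

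\bibitem{CFMZ} G. Cheng, X. Fang, X. Ma and H. Zhang, \emph{Strict Hausdorff-dimension drop for quartic Salem Bernoulli convolutions}, arXiv:2610.12072.

\bibitem{Duren} P. L. Duren, \emph{Theory of $H^p$ Spaces}, Academic Press, 1970.

\bibitem{Erdos39} P. Erd\H{o}s, \emph{On a family of symmetric Bernoulli convolutions}, Amer. J. Math. 61 (1939).

\bibitem{Erdos40} P. Erd\H{o}s, \emph{On the smoothness properties of a family of Bernoulli convolutions}, Amer. J. Math. 62 (1940).

\bibitem{Garsia} A. M. Garsia, \emph{Arithmetic properties of Bernoulli convolutions}, Trans. Amer. Math. Soc. 102 (1962).

\bibitem{Ginibre} J. Ginibre, \emph{General formulation of Griffiths' inequalities}, Comm. Math. Phys. 16 (1970).

\bibitem{Hochman} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. 180 (2014).

\bibitem{Kahane} J.-P. Kahane, \emph{Sur la distribution de certaines s\'eries al\'eatoires}, Bull. Soc. Math. France, M\'em. 25 (1971).

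\bibitem{Kittle} S. Kittle, \emph{Absolutely continuous self-similar measures with exponential separation}, arXiv:2103.12684.

\bibitem{KK24} S. Kittle and C. Kogler, \emph{On absolute continuity of inhomogeneous and contracting on average self-similar measures}, arXiv:2409.18936.

\bibitem{KK26} S. Kittle and C. Kogler, \emph{On $L^p$ density of self-similar measures and Bernoulli convolutions}, arXiv:2611.17277.

\bibitem{Lehmer} D. H. Lehmer, \emph{Factorization of certain cyclotomic functions}, Ann. of Math. 34 (1933).

\bibitem{Mahler} K. Mahler, \emph{An inequality for the discriminant of a polynomial}, Michigan Math. J. 11 (1964).

\bibitem{NW} Yu. Nesterenko and M. Waldschmidt, \emph{On the approximation of the values of exponential function and logarithm by algebraic numbers}, Mat. Zapiski 2 (1996), 23--42; arXiv:math/0002047.

\bibitem{OpenAI} OpenAI, \emph{Arithmetic classification and non-Pisot singularity for Bernoulli convolutions}, preprint, October 2026, github.com/openai/math.

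\bibitem{PSS} Y. Peres, W. Schlag and B. Solomyak, \emph{Sixty years of Bernoulli convolutions}, in: Fractal Geometry and Stochastics II, Progr. Probab. 46, Birkh\"auser, 2000.

\bibitem{Pisot} C. Pisot, \emph{La r\'epartition modulo $1$ et les nombres alg\'ebriques}, Ann. Scuola Norm. Sup. Pisa 7 (1938).

\bibitem{RS} O. Regev and N. Stephens-Davidowitz, \emph{An inequality for Gaussians on lattices}, SIAM J. Discrete Math. 31 (2017).

\bibitem{Salem} R. Salem, \emph{Algebraic Numbers and Fourier Analysis}, D. C. Heath, 1963.

\bibitem{Schmidt} W. M. Schmidt, \emph{On heights of algebraic subspaces and diophantine approximations}, Ann. of Math. 85 (1967).

\bibitem{Shmerkin14} P. Shmerkin, \emph{On the exceptional set for absolute continuity of Bernoulli convolutions}, Geom. Funct. Anal. 24 (2014).

\bibitem{Shmerkin19} P. Shmerkin, \emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. 189 (2019).

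\bibitem{Solomyak} B. Solomyak, \emph{On the random series $\sum\pm\lambda^n$ (an Erd\H{o}s problem)}, Ann. of Math. 142 (1995).

\bibitem{VarjuAC} P. P. Varj\'u, \emph{Absolute continuity of Bernoulli convolutions for algebraic parameters}, J. Amer. Math. Soc. 32 (2019).

\bibitem{VarjuDim} P. P. Varj\'u, \emph{On the dimension of Bernoulli convolutions for all transcendental parameters}, Ann. of Math. 189 (2019).

\end{thebibliography}

\end{document}
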